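\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\jw}{\langle w\rangle}
\newcommand{\one}{\mathbf 1}

\title{Shock profiles of arbitrary strength for the Landau equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every supersonic Maxwellian is connected to its Rankine--Hugoniot conjugate by a non-negative travelling wave of the Landau equation. The Mach number is arbitrary, and all potentials from Coulomb to hard spheres are covered. Earlier constructions were limited to shocks of small amplitude. The wave solves the equation in the sense of distributions, without renormalization or defect measure. The proof has two ingredients: a self-improving estimate, which turns a bound on the momentum flux into bounds on all velocity moments without any ellipticity assumption, and a boundary condition that uses the entropy flux to hold a shock in the middle of a long slab.
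\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article is about large solutions of the Landau equation $(\partial_t+v\cdot\nabla_x)f=Q(f,f)$, the nonlinear kinetic Fokker--Planck equation of plasma physics. For $v\in\R^3$ and $\gamma\in[-3,1]$, the collision operator is
\[
Q(f,f)=\nabla_v\cdot\int_{\R^3}|v-w|^{\gamma+2}\,\Pi(v-w)\big(f(w)\nabla f(v)-f(v)\nabla f(w)\big)\dd w ,
\]
where $\Pi(z)$ is the orthogonal projection onto $z^\perp$. The physical case is the Coulomb potential, $\gamma=-3$.

The regularity theory of kinetic Fokker--Planck equations with rough coefficients was developed with this equation in view. It includes the Harnack inequality of \cite{GIMV} and the Gehring lemma of Guerand, Imbert and Mouhot \cite{GIM}. These results need bounded and uniformly elliptic coefficients. For the Landau equation this means assuming bounds on the local mass, energy and entropy, and the central difficulty far from equilibrium is to do without such assumptions. We address it for the basic example of a gas far from equilibrium, a strong shock wave.

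By Galilean invariance, a planar travelling wave can be taken stationary, so that
\begin{equation}\label{e:main}
v_1\partial_xf=Q(f,f),\qquad (x,v)\in\R\times\R^3 .
\end{equation}
We write $v=(v_1,v_\perp)$ and consider \emph{axisymmetric} functions, which depend only on $v_1$ and $|v_\perp|$. The axisymmetric Maxwellians are $\rho(2\pi T)^{-3/2}\exp(-|v-ue_1|^2/2T)$ with $\rho,T>0$. The \emph{fluxes}
\[
(j,P,E)=\int v_1\,(1,v_1,|v|^2)\,f\dd v
\]
of a solution do not depend on $x$. Let $M_-$ be a Maxwellian with parameters $(\rho_-,u_-,T_-)$ which is \emph{supersonic}, that is $u_->\sqrt{5T_-/3}$. Exactly one other axisymmetric Maxwellian $M_+$ has the same fluxes. It is given by the Rankine--Hugoniot relations
\begin{equation}\label{e:RH}
u_+=\frac{u_-^2+5T_-}{4u_-},\qquad \rho_+=\frac{\rho_-u_-}{u_+},\qquad T_+=u_+\,\frac{3u_-^2-T_-}{4u_-}.
\end{equation}
Our main result is that these two states are always connected. Below, $\rho=\int f\dd v$ is the density and $D(f)\ge0$ is the entropy dissipation, recalled in \eqref{e:weak}.

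\begin{theorem}[Shock profiles of arbitrary strength]\label{t:shock}
Let $\gamma\in[-3,1]$, let $M_-$ be any supersonic Maxwellian and let $M_+$ be given by \eqref{e:RH}. There exists a non-negative axisymmetric weak solution $f$ of \eqref{e:main}, with the same fluxes as $M_\pm$, such that for every $k\ge0$,
\[
\lim_{x\to\pm\infty}\int_x^{x+1}\!\!\int_{\R^3}\jv^k\,|f-M_\pm|\dd v\dd x'=0 .
\]
Its density is bounded from below by a positive constant, and
\begin{gather*}
\operatorname*{ess\,sup}_{x\in\R}\int v_1^2\jv^kf\dd v+\sup_{x\in\R}\int_x^{x+1}\Big(\int\jv^kf\dd v\Big)^{5/3}\dd x'<\infty\quad\text{for every }k,\\
\int_\R D(f)\dd x\le\int v_1\big(M_-\log M_--M_+\log M_+\big)\dd v .
\end{gather*}
\end{theorem}

\begin{remark}
Weak solutions are solutions in the sense of distributions, see Definition~\ref{d:weak}. We do not prove that the profile is smooth, nor that it is unique up to translation.
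\end{remark}

Our second result is the inequality that replaces the hydrodynamic assumptions. Its hypotheses are the two bounds that the conservation of the fluxes provides for free:
\begin{equation}\label{e:hyp}
\rho\ge c_0,\qquad \int v_1^2f\dd v\le C_0 .
\end{equation}
For an integer $p\ge4$, $t\ge1$ and $\kappa\ge0$, we use the weights
\[
\Phi_t(s)=\frac{s^{p+4}}{(s^2+t)^2},\qquad \Theta_{t,\kappa}(v)=\Phi_t(|v|^2)\Big(1+\kappa\frac{v_1}{|v|}\Big).
\]
Admissible densities are axisymmetric functions of $v$ for which all the terms make sense, see Definition~\ref{d:adm}.

\begin{theorem}[Moment inequality without hydrodynamic bounds]\label{t:moment}
Let $\gamma\in[-3,1]$, $p\ge4$ and $c_0,C_0>0$. There exist $\kappa_0\in(0,1/2]$, $c_1>0$ and, for every $\delta>0$, a constant $C_\delta$ with the following property. If $f$ is admissible and satisfies \eqref{e:hyp}, then for all $t\ge1$ and $\kappa\in[0,\kappa_0]$,
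\[
\frac1\rho\int Q(f,f)\,\Theta_{t,\kappa}\le-c_1\int\Phi_t(|v|^2)|v|^\gamma f+\delta\,\frac{D(f)}\rho\int v_1^2|v|^{2p-1}f+C_\delta\Big(\frac1{t^2}+\frac{D(f)}\rho\Big).
\]
\end{theorem}

\subsection{Comments on the main results and their proofs}

The profile is a limit of approximate solutions in long slabs. One must prevent the shock from drifting to a wall, and prevent the walls from changing its end states. We inject $M_-$ at the left wall and $\lambda M_-$ at the right wall, and follow the flux $H$ of the entropy relative to $M_-$, which is non-positive and non-increasing in $x$. If $\lambda=1$, then $H=0$. If $\lambda$ is large, then the momentum flux is large, and this forces $H$ to be substantially negative. A fixed point argument therefore finds $\lambda$ for which $H$ takes a small negative value in the middle of the slab. No Maxwellian with nearly the right fluxes has such an entropy flux, so the limit is not constant. Moreover, because $M_-$ is supersonic, the other Maxwellians close to it have $H>0$. The upstream state of the limit is thus exactly $M_-$.

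The rest of the proof consists of estimates that are uniform in the length of the slab. The momentum flux says nothing about particles with $v_1\approx0$, which might be very dense or carry a large transverse energy. Such configurations are anisotropic, so they dissipate entropy. Lemma~\ref{l:sphere} expresses this by a multiplicative inequality on each collision sphere, and Theorem~\ref{t:moment} follows from it.

Theorem~\ref{t:moment} plays the role that a reverse H\"older inequality plays in \cite{GIM}, with decay in velocity in place of integrability. We apply it with $t$ growing like the distance to a given point. The term $\kappa v_1/|v|$ then produces the moment $\int v_1^2|v|^{2p-1}f$ at that point. The same moment appears on the right hand side with the small factor $\delta$, and it is absorbed by choosing the point where it is largest. The results of \cite{GIM} are not used in the proofs.

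\subsection{Short review of literature}

Navier--Stokes shock profiles of any strength go back to Gilbarg \cite{Gil}. For the Boltzmann equation with angular cutoff, profiles of small amplitude were constructed by Caflisch and Nicolaenko \cite{CN}. Their positivity was proved by Liu and Yu \cite{LY}, see also \cite{MZ}. The closest earlier work is that of Albritton, Bedrossian and Novack \cite{ABN}, who constructed profiles of small amplitude for the Landau equation. All these results perturb a sonic Maxwellian. Strong profiles are known for simplified models, such as the Broadwell model \cite{Caf} and the Perthame--Tadmor model \cite{Gol}. To our knowledge, they were not known for either the Landau or the Boltzmann equation.

For the inhomogeneous Landau equation with large data, the general theory gives renormalized solutions with a defect measure \cite{Vil96} and conditional regularity \cite{GIMV,HS}. Singularities can form for potentials harder than those considered here \cite{BCG}. Unconditional bounds were recently obtained for the Landau--Fermi--Dirac equation \cite{GH} and for the hard-sphere Boltzmann equation in one space dimension \cite{Zhu}.

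We borrow several ideas. Using the mass as a space variable, and the entropy dissipation to control particles with small $v_1$, is classical for the Boltzmann equation in a slab \cite{AN,Cer}. Entropy fluxes were used to constrain the far field of half-space problems in \cite{BGH}. The weak formulation for soft potentials comes from \cite{Vil98}, and its description by diffusions on spheres is central in \cite{GS}. Lemma~\ref{l:povzner} is a Povzner inequality in the style of \cite{DV}. The second step of Lemma~\ref{l:compact} is the argument of Desvillettes \cite{Des}. Our Galerkin scheme is an entropy-based moment closure \cite{Lev}.

\subsection{Organization and notation}

Section~\ref{s:prelim} collects the tools. Theorem~\ref{t:moment} is proved in Section~\ref{s:moment}, the approximate problem is studied in Section~\ref{s:slab}, and Theorem~\ref{t:shock} is proved in Section~\ref{s:shock}.

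We write $\jv=(1+|v|^2)^{1/2}$ and $v_1^\pm=\max(\pm v_1,0)$. Integrals without a differential are taken in $v\in\R^3$, and double ones in $(v,w)\in\R^6$. For a density $f$ we set
\[
m_k=\int\jv^kf,\qquad d=\frac{D(f)}\rho .
\]
From now on $M=M_-$, its fluxes are $(j,P,E)$, and $\cH(f)=f\log(f/M)-f+M\ge0$.

\section{Preliminaries}\label{s:prelim}

\subsection{Collision spheres}

For $(v,w)\in\R^6$ we set
\[
z=v-w,\qquad\sigma=z/|z|,\qquad S=|v|^2+|w|^2,\qquad F=f(v)f(w),\qquad\hat\varphi=\varphi(v)+\varphi(w).
\]
Fixing $v+w$ and $|z|$ and letting $\sigma$ vary in $\mathbb S^2$ gives a \emph{collision sphere}. The measure $\dd v\dd w$ is the product of $\dd\sigma$ and of a measure on the set of spheres. A function is \emph{invariant} if it is constant on each sphere, as $|z|$ and $S$ are. A set is invariant if it is a union of spheres. Since $\nabla_\sigma=\frac12|z|\,\Pi(z)(\nabla_v-\nabla_w)$, the usual weak form of $Q$ and the entropy dissipation read
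\begin{equation}\label{e:weak}
\int Q(f,f)\varphi=2\iint|z|^\gamma F\,\Delta_\sigma\hat\varphi,\qquad D(f)=8\iint|z|^\gamma\big|\nabla_\sigma\sqrt F\big|^2 .
\end{equation}
Here $\Delta_\sigma\hat\varphi=\frac14|z|^2\,\Pi(z):(\nabla^2\varphi(v)+\nabla^2\varphi(w))-z\cdot(\nabla\varphi(v)-\nabla\varphi(w))$. It vanishes for $\varphi=1,v_1,|v|^2$, and
\begin{equation}\label{e:lap}
|\Delta_\sigma\hat\varphi|\le C|z|^2\sup_{B_{\sqrt S}}|\nabla^2\varphi| .
\end{equation}
The function $\xi=|v|^2-|w|^2=z\cdot(v+w)$ is linear on each sphere, and
\begin{equation}\label{e:xi}
\Delta_\sigma\xi=-2\xi,\qquad|\nabla_\sigma\xi|=2|v\times w| .
\end{equation}

\subsection{Weak solutions}

Let $\cL$ be the Fr\'echet space of functions $f$ such that $\jv^kf\in L^1\cap L^2(\R^3)$ for all $k$. A \emph{test function} is a $C^2$ function of $v$ whose derivatives of order at most two grow at most polynomially. For such $\varphi$, \eqref{e:lap} gives $|z|^\gamma|\Delta_\sigma\hat\varphi|\le C|z|^{-1}\jv^k\jw^k$ for some $k$. Hence the first integral in \eqref{e:weak} converges absolutely and is continuous on $\cL$. Since $|f\log f|\le f^2+\sqrt f$, the maps $f\mapsto\int v_1^\pm\cH(f)$ are continuous on the non-negative elements of $\cL$.

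\begin{definition}[Admissible densities]\label{d:adm}
A non-negative axisymmetric function $f\neq0$ on $\R^3$ is \emph{admissible} if $m_k<\infty$ for all $k$, $\jv^{-3/2}\sqrt f\in H^1(\R^3)$ and $D(f)<\infty$.
\end{definition}

By Sobolev's inequality and interpolation, admissible densities belong to $\cL$. Moreover $\sqrt F$ is in $H^1$ of almost every collision sphere. If $D(f)=0$, then $F$ is constant on almost every sphere, and $f$ is a Maxwellian by Boltzmann's theorem \cite{CIP,Vil02}.

\begin{definition}[Weak solutions]\label{d:weak}
A function $f\in L^1_{\rm loc}(\R\times\R^3)$ is a \emph{weak solution} of \eqref{e:main} if $f(x,\cdot)$ is admissible for almost every $x$ and if, for every test function $\varphi$, the functions $\int v_1\varphi f$ and $\int Q(f,f)\varphi$ are in $L^1_{\rm loc}(\R)$ and the second is the distributional derivative of the first.
\end{definition}

\subsection{An uncertainty principle on the sphere}

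\begin{lemma}[Uncertainty principle]\label{l:sphere}
Let $G\ge0$ with $\sqrt G\in H^1(\mathbb S^2)$. Set $N=\int G\dd\sigma$, $N_1=\int\sigma_1^2G\dd\sigma$ and $I=\int|\nabla_\sigma\sqrt G|^2\dd\sigma$. Then
\begin{itemize}
\item[(i)] $N\le3N_1+2\sqrt{N_1I}$;
\item[(ii)] $|\int GZ\dd\sigma|\le C\|Z\|_\infty\sqrt{N_1I}$ for every bounded $Z$ with zero mean.
\end{itemize}
\end{lemma}

\begin{proof}
Since $\Delta_\sigma\sigma_1^2=2-6\sigma_1^2$, an integration by parts gives $2N-6N_1\le4\sqrt{N_1I}$, which is (i). The Poincar\'e inequality in $L^1$ gives $|\int GZ\dd\sigma|\le C\|Z\|_\infty\sqrt{NI}$. This proves (ii) if $N\le6N_1$. Otherwise (i) gives $N\le4\sqrt{N_1I}$, and we use $|\int GZ\dd\sigma|\le\|Z\|_\infty N$.
\end{proof}

We apply the lemma to $F$ on each sphere and use the Cauchy--Schwarz inequality on the set of spheres. For admissible $f$ and invariant $W\ge0$, part (i) gives
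\begin{equation}\label{e:H1}
\iint WF\le3\iint W\sigma_1^2F+C\sqrt D\,\Big(\iint W^2|z|^{-\gamma}\sigma_1^2F\Big)^{1/2}.
\end{equation}
If $\cR$ is an invariant set on which $\sup_{B_{\sqrt S}}|\nabla^2\varphi|\le W$, part (ii) and \eqref{e:lap} give
\begin{equation}\label{e:H2}
\Big|\iint_\cR|z|^\gamma F\Delta_\sigma\hat\varphi\Big|\le C\sqrt D\,\Big(\iint_\cR W^2|z|^{\gamma+2}z_1^2F\Big)^{1/2}.
\end{equation}

\subsection{Compactness}

\begin{lemma}[Compactness]\label{l:compact}
Let $f^n$ be admissible densities such that $D(f^n)$ and each moment $m_k(f^n)$ are bounded. Assume that no subsequence converges weakly to zero or to a multiple of a Dirac mass. Then a subsequence converges in $\cL$ to an admissible $f$, and $D(f)\le\liminf D(f^n)$ along it.
\end{lemma}

\begin{proof}
We extract a subsequence converging weakly to a measure $\mu$.

\emph{Step 1: non-degeneracy.} Let $e$ be a unit vector and let $\zeta\ge0$ be continuous, invariant and compactly supported in $\{z\ne0\}$. The embedding $H^1(\mathbb S^2)\subset L^4(\mathbb S^2)$ gives
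\[
\iint\zeta F^n\one_{|\sigma\cdot e|<\delta}\le C\delta^{1/2}\iint\zeta\big(F^n+|\nabla_\sigma\sqrt{F^n}|^2\big)\le C_\zeta\,\delta^{1/2}.
\]
Hence $\mu\otimes\mu(\{z\cdot e=0,\ z\ne0\})=0$, so the restriction of $\mu$ to any plane is carried by one point. Let $v_0\in\R^3$. If the restriction of $\mu$ to $\R^3\setminus\{v_0\}$ were carried by a plane, then $\mu$ would be carried by two points, hence by a plane, hence by one point. This is excluded. So there is a non-negative $\chi\in C_c^\infty(\R^3\setminus\{v_0\})$ for which the Gram matrix of $1,w_1,w_2,w_3$ in $L^2(\chi\mu)$ is invertible. By compactness, there are finitely many such functions $\chi$ and $c>0$ such that every $v\in\R^3$ is at distance at least $c$ from the support of one of them.

\emph{Step 2: Fisher information.} Let $n$ be large. Set $u=\sqrt{f^n}$ and
\[
q(v,w)=z\times\big(u(w)\nabla u(v)-u(v)\nabla u(w)\big),\qquad\text{so that}\quad D(f^n)=2\iint|z|^\gamma|q|^2 .
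\]
Given $v$, choose $\chi$ as above. For $i=1,2,3$ there is a function $\omega$, equal to $\chi$ times an affine function with uniformly bounded coefficients, such that $\int\omega f^n\dd w=0$ and $\int w\,\omega f^n\dd w=-e_i$. An integration by parts gives
\[
\int q(v,w)\,\omega(w)u(w)\dd w=e_i\times\nabla u(v)+\frac12u(v)\int z\times\nabla\omega(w)\,f^n(w)\dd w .
\]
On the support of $\chi$ we have $|z|^\gamma\ge c\jv^{-3}$. Therefore
\[
\jv^{-3}|\nabla u(v)|^2\le Cu(v)^2+C\int|z|^\gamma|q|^2\dd w ,
\]
and $\jv^{-3/2}\sqrt{f^n}$ is bounded in $H^1$. Rellich's theorem, Sobolev's inequality and the moment bounds give convergence in $\cL$ along a subsequence. Finally $\sqrt{F^n}\to\sqrt F$ weakly in $H^1_{\rm loc}(\R^6)$, which gives the lower semicontinuity of $D$.
\end{proof}

\subsection{Maxwellians with given fluxes}

\begin{lemma}[Rigidity of the supersonic state]\label{l:maxw}
There exist $s_0>0$ and $0<r\le\min(1,j/2,E/2)$ such that the following holds whenever $|(j',P',E')-(j,P,E)|\le r$.
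\begin{itemize}
\item[(i)] We have $j'E'>(P')^2$.
\item[(ii)] Exactly two axisymmetric Maxwellians $M'_-$ and $M'_+$ have fluxes $(j',P',E')$.
\item[(iii)] We have $\int v_1\cH(M'_+)<-s_0$. We have $\int v_1\cH(M'_-)\ge0$, with equality only if $M'_-=M$.
\end{itemize}
\end{lemma}

\begin{proof}
The fluxes of a Maxwellian are $\rho u$, $\rho(u^2+T)$ and $\rho u(u^2+5T)$. Thus $jE-P^2=\rho_-^2T_-(3u_-^2-T_-)>0$, which gives (i) for small $r$.

Prescribing the fluxes $(j,P,E)$ amounts to $\rho=j/u$, $T=u(P/j-u)$ and $4ju^2-5Pu+E=0$. This equation has the two simple roots $0<u_+<u_-$, and $T_\pm>0$. So (ii) holds for small $r$, and $M'_\pm\to M_\pm$ as $r\to0$.

Since $M_+$ and $M$ have the same fluxes,
\[
\int v_1\cH(M_+)=\int v_1(M_+\log M_+-M\log M)=\frac{3j}2\log\frac{\psi(u_-)}{\psi(u_+)},\qquad\psi(u)=u^{5/3}\Big(\frac Pj-u\Big).
\]
We have $\psi'(u)=\frac83u^{2/3}(\bar u-u)$, where $\bar u=5P/8j$ is the midpoint of $[u_+,u_-]$. Hence $\psi(u_-)<\psi(u_+)$, and the first part of (iii) follows by continuity.

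Write $M'_-=Me^\phi$ with $\phi$ small in the span of $1,v_1,|v|^2$. Then $\int v_1\cH(M'_-)=\frac12\int v_1\phi^2M+O(\|\phi\|^3)$. With $\tilde v=(v-u_-e_1)/\sqrt{T_-}$, a computation in the orthogonal basis $1,\tilde v_1,|\tilde v|^2-3$ of this span in $L^2(M)$ shows that the form $\int v_1\phi^2M$ has eigenvalues $u_-$ and $u_-\pm\sqrt{5T_-/3}$. They are positive because $M$ is supersonic.
\end{proof}

\section{Proof of the moment inequality}\label{s:moment}

In this section $f$ is admissible and satisfies \eqref{e:hyp}. Constants depend only on $\gamma,p,c_0,C_0$ unless indicated otherwise. We write $\Phi=\Phi_t$ and $\Theta=\Theta_{t,\kappa}$. Uniformly in $t\ge1$ and $\kappa\le1$,
\begin{equation}\label{e:Phi}
p\le\frac{s\Phi'}\Phi\le p+4,\qquad|\Phi''|\le\frac{C\Phi}{s^2},\qquad\Phi\le\min\Big(s^p,\frac{s^{p+4}}{t^2}\Big),\qquad\sup_{B_{\sqrt S}}|\nabla^2\Theta|\le\frac{C\Phi(S)}S .
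\end{equation}
In particular $\Phi(s)/s^p$ is non-decreasing and $\Phi(2s)\le C\Phi(s)$. We set
\[
\Gamma=\Phi(S)S^{\gamma/2},\qquad X=\int v_1^2|v|^{2p-1}f,\qquad Y=\int\Phi(|v|^2)|v|^\gamma f .
\]
Since $\Phi(s)s^{\gamma/2}$ increases with $s$,
\begin{equation}\label{e:lower}
\iint\Gamma F\ge\rho\,Y .
\end{equation}

\subsection{Bounded energies}

\begin{lemma}[Bounded energies]\label{l:low}
We have $\displaystyle\iint\frac{S}{(1+S)^2}F\le C\rho\,(1+\sqrt d)$.
\end{lemma}

\begin{proof}
Write $S=|z|^2+2v_1w_1+2v_\perp\cdot w_\perp$. The last term does not contribute, by the symmetry $w_\perp\mapsto-w_\perp$. The second one contributes at most $2C_0\rho$. For the first one we use \eqref{e:H1} with $W=|z|^2(1+S)^{-2}$. Both $W\sigma_1^2$ and $W^2|z|^{-\gamma}\sigma_1^2$ are bounded by $Cz_1^2$, and $\iint z_1^2F\le2C_0\rho$.
\end{proof}

\subsection{Collisions between a fast and a slow particle}

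\begin{lemma}[Povzner inequality]\label{l:povzner}
There exist $\alpha\in(0,1/25)$, $\kappa_0\in(0,1/2]$ and $c>0$ such that, for $\kappa\le\kappa_0$,
\[
\Delta_\sigma\hat\Theta\le-c\,\Phi(S)\qquad\text{whenever }\min(|v|^2,|w|^2)\le2\alpha S .
\]
\end{lemma}

\begin{proof}
Assume first that $\kappa=0$. Since $|v|^2=(S+\xi)/2$ and $|w|^2=(S-\xi)/2$, \eqref{e:xi} gives
\[
\Delta_\sigma\hat\Theta=\big(\Phi''(|v|^2)+\Phi''(|w|^2)\big)|v\times w|^2-\big(\Phi'(|v|^2)-\Phi'(|w|^2)\big)\big(|v|^2-|w|^2\big).
\]
Let $|w|^2\le2\alpha S$. By \eqref{e:Phi}, the first term is at most $C\alpha\Phi(S)$, while $\Phi'(|w|^2)\le C\alpha\Phi(S)/S$ and $\Phi'(|v|^2)\ge c\Phi(S)/S$. This proves the claim for small $\alpha$. By \eqref{e:lap}, the part of $\Theta$ proportional to $\kappa$ adds at most $C\kappa\Phi(S)$.
\end{proof}

\subsection{Collisions between two fast particles}

Let $\Omega=\{\min(|v|^2,|w|^2)\ge\alpha S\}$. On $\Omega$, the quantities $|v|^2$, $|w|^2$ and $S$ are comparable. For $R\ge2$ we define
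\[
B=\iint_{\Omega\cap\{S>R\}}\Gamma\,\frac{v_1^2+w_1^2}S\,F,\qquad K=\iint_{\Omega\cap\{S>R\}}\Gamma\,\frac{\Phi(S)}{\sqrt S}\,\frac{z_1^2}{|z|}\,F .
\]

\begin{lemma}[Two fast particles]\label{l:fast}
We have $B\le CR^{-1}Y$ and $K\le C\iint\Gamma F+CR^{-1/4}XY$.
\end{lemma}

\begin{proof}
On $\Omega$ we have $\Gamma\le C\Phi(|w|^2)|w|^\gamma$, and the same bound with $v$ in place of $w$. With \eqref{e:hyp}, this gives the estimate of $B$.

By axisymmetry, we may replace $z_1^2/|z|$ in $K$ by its average over the rotations of $w_\perp$. We claim that this average is at most
\[
S^{-p}+C\,(v_1^2+w_1^2)\,\frac{\log S}{\sqrt S}\qquad\text{on }\Omega\cap\{S\ge2\}.
\]
If $|z_1|\le S^{-p}$, use $z_1^2/|z|\le|z_1|$. If $v_1^2+w_1^2\ge\alpha S/2$, use $z_1^2/|z|\le\sqrt{2S}$. In the remaining case $|v_\perp|^2$ and $|w_\perp|^2$ are at least $\alpha S/2$. Then $|z|\ge c(S^{-p}+\sqrt S\,|\omega|)$, where $\omega\in[-\pi,\pi]$ is the angle between $v_\perp$ and $w_\perp$, and the claim follows by integration in $\omega$.

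Since $\Phi(S)\le S^p$, the term $S^{-p}$ contributes at most $\iint\Gamma F$. For the other one, we note that on $\Omega$,
\[
\Gamma\,\frac{\Phi(S)}{\sqrt S}\,v_1^2\,\frac{\log S}{\sqrt S}\le C\,\frac{\log S}{\sqrt S}\;v_1^2|v|^{2p-1}\;\Phi(|w|^2)|w|^\gamma ,
\]
and symmetrically for $w_1^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:moment}}

\begin{proof}[Proof of Theorem~\ref{t:moment}]
We split $\R^6$ into the invariant sets
\[
\cR_0=\{S\le R\},\qquad\cR_1=\{S>R,\ |z|^2<S/4\},\qquad\cR_2=\{S>R,\ |z|^2\ge S/4\},
\]
and set $A_i=\iint_{\cR_i}|z|^\gamma F\Delta_\sigma\hat\Theta$. Note that $\cR_1\subset\Omega$, because $\min(|v|,|w|)\ge\sqrt{S/2}-\sqrt S/2\ge\sqrt S/5$ there.

On $\cR_0$ we have $\Phi(S)\le t^{-2}S^{p+4}$. Hence \eqref{e:H2}, \eqref{e:Phi} and Lemma~\ref{l:low} give
\begin{equation}\label{e:R0}
|A_0|+\iint_{\cR_0}\Gamma F\le C_R\,t^{-2}\rho\,(1+d).
\end{equation}
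On $\cR_1$ we use \eqref{e:H2} with $W=C\Phi(S)/S$. Since $\gamma\ge-3$, we have $|z|^{\gamma+3}\le CS^{(\gamma+3)/2}$, so that
\begin{equation}\label{e:R1}
|A_1|\le C\sqrt{DK}.
\end{equation}

We turn to $\cR_2$. Let $\chi\in[0,1]$ be a Lipschitz function of $\min(|v|^2,|w|^2)/S$, which vanishes outside $\Omega$ and equals $1$ when this ratio exceeds $2\alpha$. Then $|\nabla_\sigma\chi|\le C$. Lemma~\ref{l:povzner} and \eqref{e:lap} give $\Delta_\sigma\hat\Theta\le(-c+C\chi^2)\Phi(S)$. We apply Lemma~\ref{l:sphere}(i) to $G=\chi^2F$ and use Young's inequality on the term containing $\nabla_\sigma\chi$. On each sphere, this gives
\[
\int(-c+C\chi^2)F\dd\sigma\le-\frac c2\int F\dd\sigma+C\int\sigma_1^2\chi^2F\dd\sigma+C\Big(\int\sigma_1^2\chi^2F\dd\sigma\int|\nabla_\sigma\sqrt F|^2\dd\sigma\Big)^{1/2}.
\]
We multiply by $|z|^\gamma\Phi(S)$ and integrate over $\cR_2$, where $|z|^2$ is comparable to $S$:
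\begin{equation}\label{e:R2}
A_2\le-c\iint_{\cR_2}\Gamma F+CB+C\sqrt{DK}.
\end{equation}

The negative term also controls $\cR_1$. Let $\tilde w=(w_1,-w_\perp)$. If $(v,w)$ and $(v,\tilde w)$ both lie in $\cR_1$, then $|v_\perp|^2+|w_\perp|^2<S/4$, and so $v_1^2+w_1^2\ge3S/4$. Since $\Gamma F$ is unchanged by $w\mapsto\tilde w$,
\begin{equation}\label{e:refl}
\iint_{\cR_1}\Gamma F\le\iint_{\cR_2}\Gamma F+\frac43B .
\end{equation}

We add \eqref{e:R0}, \eqref{e:R1} and \eqref{e:R2}, and use \eqref{e:refl}, Lemma~\ref{l:fast}, $D=\rho d$ and $\rho\ge c_0$. This yields
\[
\int Q(f,f)\Theta\le-c\iint\Gamma F+\frac{C\rho Y}R+C\Big(\rho d\iint\Gamma F\Big)^{1/2}+\frac{C\rho}{R^{1/8}}\sqrt{dXY}+C_R\,t^{-2}\rho\,(1+d),
\]
with $c$ and $C$ independent of $R$. By Young's inequality and \eqref{e:lower}, for all large $R$,
\[
\frac1\rho\int Q(f,f)\Theta\le-\frac c4Y+CR^{-1/4}dX+C_R(t^{-2}+d).
\]
It remains to choose $R$ such that $CR^{-1/4}\le\delta$.
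\end{proof}

\subsection{A bound on the density}

A cold and dense gas cannot carry an energy flux without dissipating entropy.

\begin{lemma}[Density bound]\label{l:density}
Assume in addition that $\int v_1^2\jv^{10}f\le C_2$ and $\int|v_1||v|^2f\ge c_2>0$. Then, with $C$ depending also on $c_2$ and $C_2$,
\[
\rho\le C(1+d)^{3/2}+2\int_{|v|>1}f .
\]
\end{lemma}

\begin{proof}
We may assume that $\int_{|v|\le1}f\ge\rho/2$. Let $q_2=\int|v|^2\jv^{-4}f$ and $q_4=\int|v|^4\jv^{-10}f$. Lemma~\ref{l:low} gives $q_2\le C(1+\sqrt d)$, and the Cauchy--Schwarz inequality gives $q_4\ge c_2^2/C_2$. By \eqref{e:xi}, on each sphere,
\[
2\int\xi^2F\dd\sigma=\int|\nabla_\sigma\xi|^2F\dd\sigma+2\int\xi\sqrt F\,\nabla_\sigma\sqrt F\cdot\nabla_\sigma\xi\dd\sigma .
\]
We integrate this against $W=(1+S)^{-5}$. Since $S^2=\xi^2+4|v|^2|w|^2$ and $|\nabla_\sigma\xi|\le2|v||w|$,
\[
\iint WS^2F\le C\iint W|v|^2|w|^2F+C\sqrt D\,\Big(\iint W^2|z|^{-\gamma}\xi^2|v|^2|w|^2F\Big)^{1/2}.
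\]
The left hand side is at least $c\rho q_4$. The first integral on the right is at most $q_2^2$, because $1+S\ge\jv\jw$. As $\xi^2\le2S|z|^2$, we have $W^2|z|^{-\gamma}\xi^2\le CS(1+S)^{-15/2}$, so the last integral is at most $Cq_2q_4$. Hence $\rho q_4\le C(q_2^2+dq_2)\le C(1+d)^{3/2}$.
\end{proof}

\section{The problem in a slab}\label{s:slab}

\subsection{A discrete problem}

We use the mass variable $\dd y=\rho\dd x$, in which \eqref{e:main} reads $v_1\partial_yf=Q(f,f)/\rho$. We discretize it by an upwind scheme and add a small relaxation term. Given an integer $n\ge1$, we set
\[
h=n^{-1/2},\qquad\eps=n^{-2},\qquad\nu(v)=e^{|v|}.
\]
The unknowns are densities $f_{-n},\dots,f_n$ and a number $\lambda$. We write $\rho_i$ and $d_i$ for the quantities associated with $f_i$. The boundary data are $f_{-n-1}=M$ and $f_{n+1}=\lambda M$. For $-n-1\le i\le n$ we define
\[
g_i=f_i\one_{v_1>0}+f_{i+1}\one_{v_1<0},\qquad J_i(\varphi)=\int v_1\varphi\,g_i,\qquad H_i=\int v_1\cH(g_i).
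\]
The equations are, for $|i|\le n$,
\begin{equation}\label{e:disc}
J_i(\varphi)-J_{i-1}(\varphi)=\frac h{\rho_i}\int Q(f_i,f_i)\varphi+\eps\int\nu\,(M-f_i)\varphi .
\end{equation}

We now prescribe $\lambda$. Define $\Lambda>1$ by $\Lambda\int(v_1^-)^2M=P+2$. Let $\eta\in(0,s_0/2)$ be a small number, which is fixed in Lemma~\ref{l:flux} and depends only on $M$. Let $\ell\colon\R\to[1,\Lambda]$ be continuous, equal to $1$ on $(-\infty,-2\eta]$ and to $\Lambda$ on $[-\eta,\infty)$. We require
\begin{equation}\label{e:feedback}
\lambda=\ell(H_0).
\end{equation}
Since $\cH\ge0$ and $\cH(M)=0$, the boundary data give
\begin{equation}\label{e:Hbdry}
H_{-n-1}=-\int v_1^-\cH(f_{-n})\le0,\qquad H_n\ge-\int v_1^-\cH(\lambda M)\ge-C .
\end{equation}
From now on, constants may depend on $M$, $\gamma$ and the order of a moment, but not on $n$.

\begin{proposition}[Existence in a slab]\label{p:exist}
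There exist admissible densities $f_{-n},\dots,f_n$ and a number $\lambda$ satisfying \eqref{e:feedback}, satisfying \eqref{e:disc} for all test functions, and such that
\begin{equation}\label{e:entropy}
H_i-H_{i-1}+h\,d_i+\eps\int\nu\,\cH(f_i)\le0\qquad\text{for }|i|\le n .
\end{equation}
\end{proposition}

\begin{proof}
Let $\cV_N$ be increasing finite-dimensional spaces of axisymmetric functions in $C_c^\infty(\R^3)$. We choose them so that every such function is a $C^2$ limit of elements of $\bigcup\cV_N$ supported in a fixed ball. For $\psi=(\psi_i)\in\cV_N^{2n+1}$, set $f_i=Me^{\psi_i}$ and $\lambda=\ell(H_0)$. Let $\mathcal F_i(\psi)$ be the linear form on $\cV_N$ given by the left hand side of \eqref{e:disc} minus its right hand side. It depends continuously on $\psi$.

We have $\cH'(f_i)=\psi_i$, and $\cH$ is convex. Therefore
\[
J_i(\psi_i)-J_{i-1}(\psi_i)=\int\big(v_1^+(f_i-f_{i-1})+v_1^-(f_i-f_{i+1})\big)\psi_i\ge H_i-H_{i-1}.
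\]
Moreover $\int Q(f_i,f_i)\psi_i=-D(f_i)$, since $\widehat{\log M}$ is invariant. Hence
\begin{equation}\label{e:coercive}
\langle\mathcal F_i(\psi),\psi_i\rangle\ge H_i-H_{i-1}+h\,d_i+\eps\int\nu\,(f_i-M)\log\frac{f_i}M .
\end{equation}
By \eqref{e:Hbdry} and $(e^s-1)s\ge|s|-1$, the sum over $i$ tends to $+\infty$ as $|\psi|\to\infty$. Brouwer's theorem thus provides a zero of $\mathcal F$. It satisfies \eqref{e:entropy}, because $(f-M)\log(f/M)\ge\cH(f)$.

We let $N\to\infty$ with $n$ fixed. By \eqref{e:coercive}, $d_i$ and $\int\nu(f_i-M)\log(f_i/M)$ are bounded. The second bound shows that all moments of $f_i$ are bounded and that $f_i$ is uniformly integrable. By Fatou's lemma, it also prevents $f_i$ from tending to zero. So Lemma~\ref{l:compact} applies, and a subsequence of each $f_i$ converges in $\cL$. Then \eqref{e:feedback} and \eqref{e:entropy} pass to the limit, and so does \eqref{e:disc} for axisymmetric $\varphi\in C_c^\infty$.

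Averaging over rotations and mollifying extend \eqref{e:disc} to $C^2_c$. Applying it to increasing truncations of $\jv^k$ shows that $\int\nu\jv^kf_i<\infty$, since all the other terms converge. Dominated convergence then gives \eqref{e:disc} for all test functions.
\end{proof}

By \eqref{e:Hbdry} and \eqref{e:entropy}, $H_i$ is non-increasing, $H_i\le0$ and
\begin{equation}\label{e:diss}
\sum_ih\,d_i+\eps\sum_i\int\nu\,\cH(f_i)\le C .
\end{equation}

\subsection{Control of the fluxes}

\begin{lemma}[Fluxes and position of the shock]\label{l:flux}
We have
\begin{equation}\label{e:relax1}
\eps\sum_i\int\nu\jv\,|f_i-M|\to0\qquad\text{as }n\to\infty .
\end{equation}
If $\eta$ is small enough, then for all large $n$,
\begin{itemize}
\item[(i)] $-2\eta\le H_0\le-\eta$;
\item[(ii)] $(J_0(1),J_0(v_1),J_0(|v|^2))$ is at distance at most $r/2$ from $(j,P,E)$;
\item[(iii)] $J_i(v_1)\le P+1$ for all $i$, and each $f_i$, $|i|\le n$, satisfies \eqref{e:hyp} with $C_0=2P+2$ and $c_0=j^2/(4C_0)$.
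\end{itemize}
\end{lemma}

\begin{proof}
We use Young's inequality in the form
\begin{equation}\label{e:young}
\phi\,|f-M|\le\cH(f)+M(e^\phi-1-\phi),\qquad\phi\ge0 .
\end{equation}
With $\phi=A\jv$ and \eqref{e:diss}, the sum in \eqref{e:relax1} is at most $C/A+C_An\eps$ for every $A>0$. This proves \eqref{e:relax1}. By \eqref{e:disc}, it follows that $J_i(1)$ and $J_i(v_1)$ are independent of $i$ up to a uniform error $o(1)$.

If $H_0<-2\eta$, then $\lambda=1$, and \eqref{e:Hbdry} gives $H_0\ge H_n\ge0$, a contradiction. Hence $H_0\ge-2\eta$. By \eqref{e:Hbdry} and \eqref{e:entropy}, this implies
\[
\int v_1^-\cH(f_{-n})+\eps\sum_{i\le0}\int\nu\,\cH(f_i)\le2\eta .
\]
We use \eqref{e:young} with $\phi=\sqrt\eta\,\jv^2$ for the first term and with $\phi=|v|^2/(4T_-)$ for the second:
\[
\int v_1^-\jv^2|f_{-n}-M|\le C\sqrt\eta,\qquad\eps\sum_{i\le0}\int\nu|v|^2|f_i-M|\le C\eta+o(1),
\]
where $C$ depends only on $M$. The first bound shows that the fluxes of $g_{-n-1}$ are within $C\sqrt\eta$ of $(j,P,E)$. The second bound and \eqref{e:relax1} transfer this to $g_0$, which gives (ii) for small $\eta$.

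Consequently $J_i(v_1)\le P+1$ and $J_i(1)\ge j/2$ for all $i$. Then $\int v_1^2f_i\le J_i(v_1)+J_{i-1}(v_1)\le C_0$ and $\int v_1^+f_i\ge J_i(1)\ge j/2$, and (iii) follows from the Cauchy--Schwarz inequality. Finally, if $H_0>-\eta$, then $\lambda=\Lambda$ and $J_n(v_1)\ge\Lambda\int(v_1^-)^2M=P+2$, which is impossible.
\end{proof}

\subsection{Gain of moments}

\begin{proposition}[Gain of moments]\label{p:gain}
For every $k\ge0$ there is $C_k$ such that, for all large $n$ (independently of $k$), all $|i|\le n$ and all $y\in\R$,
\[
\int v_1^2\jv^kf_i\le C_k,\qquad\sum_{|lh-y|\le2}\ \int_{|v|\ge1}(h+\eps\nu)\,|v|^kf_l\le C_k .
\]
\end{proposition}

\begin{proof}
Fix $p\ge4$, an index $i_0\in\{-n-1,\dots,n\}$ and $\beta\in(0,1)$. For $|i|\le n+1$ we set
\[
t_i=1+\beta h|i-i_0|,\qquad\Theta_i=\Theta_{t_i,\kappa_i},\qquad\kappa_i=\kappa_0\one_{i\le i_0}.
\]
We also define
\[
X_i=\int v_1^2|v|^{2p-1}g_i,\qquad X^*=\max_iX_i,\qquad Y^*=\sum_{|i|\le n}h\int\Phi_{t_i}(|v|^2)|v|^\gamma f_i .
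\]
These quantities are finite. We take $\varphi=\Theta_i$ in \eqref{e:disc} and sum over $i$. The left hand sides add up to
\[
J_n(\Theta_{n+1})-J_{-n-1}(\Theta_{-n-1})+\sum_{i=-n-1}^nJ_i(\Theta_i-\Theta_{i+1}).
\]
The two boundary terms are bounded from below by $-C$, because $\Theta_i\ge0$ and the incoming data are at most $\Lambda M$.

The jump of $\kappa_i$ contributes $\kappa_0\int v_1^2|v|^{-1}\Phi_1(|v|^2)\,g_{i_0}$. This is at least $\kappa_0X_{i_0}/4-C$, since $\Phi_1(s)\ge s^p/4$ for $s\ge1$. For the variation of $t_i$, we use $\partial_t\Phi_t(s)=-2\Phi_t(s)/(s^2+t)$ and $|v|/(1+|v|^4)\le|v|^\gamma$. They give
\[
|v_1|\,\big|\Phi_{t_i}-\Phi_{t_{i+1}}\big|(|v|^2)\le C\beta h\,|v|^\gamma\min\big(\Phi_{t_i},\Phi_{t_{i+1}}\big)(|v|^2).
\]
Hence the remaining terms are bounded in absolute value by $C\beta(Y^*+1)$.

On the right hand side we apply Theorem~\ref{t:moment}. We have $\int v_1^2|v|^{2p-1}f_i\le2X^*$, $\sum hd_i\le C$ and $\sum ht_i^{-2}\le C/\beta$. We obtain
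\[
\frac{\kappa_0}4X_{i_0}+(c_1-C\beta)Y^*+\eps\sum_i\int\nu\,\Theta_if_i\le C\delta X^*+\frac{C_\delta}\beta .
\]
We fix $\beta$ such that $C\beta\le c_1/2$, and $\delta$ such that $C\delta\le\kappa_0/8$. Choosing $i_0$ with $X_{i_0}=X^*$ shows that $X^*\le C$. The whole left hand side is then bounded for every $i_0$. Finally, $\Phi_{t_l}(|v|^2)\ge c|v|^{2p}$ when $|v|\ge1$ and $h|l-i_0|\le3$. As $p$ is arbitrary, the proposition follows.
\end{proof}

\section{Application to shock profiles}\label{s:shock}

\subsection{Passage to the limit}

For $y\in((i-1)h,ih]$ we set $f^n(y)=f_i$ and $g^n(y)=g_i$. We denote by $\rho^n$, $d^n$, $m^n_k$ the quantities associated with $f^n$. These functions are defined on any given bounded interval once $n$ is large.

\begin{proposition}[The limit in the mass variable]\label{p:limit}
There is a measurable map $f\colon\R\to\cL$ with the following properties.
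\begin{itemize}
\item[(i)] For almost every $y$, $f(y)$ is admissible, $\rho\ge c_0$ and $\int v_1^2\jv^kf\le C_k$. Moreover $\sup_y\int_y^{y+1}m_k^{2/3}\dd y'<\infty$ for every $k$.
\item[(ii)] For every test function $\varphi$, the function $\rho^{-1}\int Q(f,f)\varphi$ is in $L^1_{\rm loc}(\R)$ and is the derivative in $y$ of $\int v_1\varphi f$. The fluxes $(j',P',E')$ of $f$ are at distance at most $r$ from $(j,P,E)$.
\item[(iii)] The function $H(y)=\int v_1\cH(f(y))$ is bounded. Outside a null set, it satisfies $H(y_2)+\int_{y_1}^{y_2}d\dd y\le H(y_1)$ for $y_1<y_2$, and
\[
-2\eta\le H\le0\ \text{ on }(-\infty,0),\qquad H\le-\eta\ \text{ on }(0,\infty).
\]
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: local bounds.} Let $I$ be a bounded interval and $\varphi$ a test function. Then
\begin{equation}\label{e:relax2}
\eps\sum_{ih\in I}\int\nu\,|f_i-M|\,|\varphi|\to0 .
\end{equation}
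Indeed, the contribution of $|v|\le R$ tends to zero by \eqref{e:relax1}, and that of $|v|>R$ is at most $C_{I,\varphi}/R$ by Proposition~\ref{p:gain}. Along a subsequence, $(J_i(1),J_i(v_1),J_i(|v|^2))$ therefore converges to a constant $(j',P',E')$, locally uniformly in $ih$. By Lemma~\ref{l:flux}, this constant is within $r/2$ of $(j,P,E)$. In particular, locally uniformly in $y$,
\begin{equation}\label{e:onesided}
\int v_1^+f^n\ge j'-o(1),\qquad\int(v_1^+)^2f^n\le P'+o(1),\qquad\int v_1^+|v|^2f^n\ge E'-o(1).
\end{equation}
So Lemma~\ref{l:density} applies on $I$ for large $n$, with constants independent of $I$. With \eqref{e:diss} and Proposition~\ref{p:gain}, it bounds the integral of $(m_k^n)^{2/3}$ over unit intervals. We can thus choose numbers $a_k>0$ such that
\begin{equation}\label{e:G}
G^n:=d^n+\sum_{k\in\mathbb N}a_k(m^n_k)^{2/3}\quad\text{satisfies}\quad\int_y^{y+1}G^n\dd y'\le C
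\end{equation}
for each $y$ and all $n$ large enough depending on $y$.

Next we use \eqref{e:H2} and the bound $|z|^{\gamma+2}z_1^2\le|z_1||z|^{\gamma+3}$. For some $k$ depending on $\varphi$, Proposition~\ref{p:gain} and $m_k\le\sqrt{\rho\,m_{2k}}$ give
\[
\Big|\int Q(f^n,f^n)\varphi\Big|\le C\sqrt{\rho^nd^n}\,\Big(m^n_k\int|v_1|\jv^kf^n\Big)^{1/2}\le C\rho^n\sqrt{d^n}\,(m_{2k}^n)^{1/4}.
\]
By H\"older's inequality,
\begin{equation}\label{e:87}
\frac1{\rho^n}\int Q(f^n,f^n)\varphi\quad\text{is bounded in }L^{8/7}(I).
\end{equation}

\emph{Step 2: convergence in measure.} If $\varphi\in C_c^\infty(\{v_1>0\})$, then $\int\varphi f_i=J_i(\varphi/v_1)$. If $\varphi\in C_c^\infty(\{v_1<0\})$, then $\int\varphi f_i=J_{i-1}(\varphi/v_1)$. In both cases the functions $y\mapsto\int\varphi f^n(y)$ are uniformly bounded by \eqref{e:hyp}. Their variation is locally bounded by \eqref{e:disc}, \eqref{e:relax2} and \eqref{e:87}. By Helly's theorem, we may assume that they converge pointwise for all $\varphi$ in a countable family which separates the elements of $\cL$.

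By Fatou's lemma, $\liminf G^n(y)<\infty$ for almost every $y$. Fix such a $y$, and any subsequence along which $G^n(y)$ is bounded. Along it, $f^n(y)$ cannot converge weakly to $a\,\delta_{v_0}$ with $a\ge0$. Indeed we could take $v_0=ue_1$ by symmetry, and \eqref{e:onesided} would give $u>0$ and
\[
j'E'\le(au)(au^3)=(au^2)^2\le(P')^2,
\]
contradicting Lemma~\ref{l:maxw}(i). So Lemma~\ref{l:compact} applies. The limit in $\cL$ is determined by the countable family above. It is therefore an admissible density $f(y)$ which does not depend on the subsequence and is measurable in $y$.

We have shown that $\operatorname{dist}_\cL(f^n(y),f(y))\,\one_{G^n(y)\le K}\to0$ for almost every $y$ and every $K$. By \eqref{e:G}, the set $I\cap\{G^n>K\}$ has measure at most $C_I/K$. Hence $f^n\to f$ locally in measure. Since translations are continuous for this convergence, the same holds for $f^n(\cdot+h)$, and so for $g^n$. Along a further subsequence, $f^n(y)$ and $g^n(y)$ converge to $f(y)$ in $\cL$ for almost every $y$. Lemma~\ref{l:compact} then gives $d(y)\le\liminf d^n(y)$.

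\emph{Step 3: conclusion.} Part (i) follows from Lemma~\ref{l:flux}, Proposition~\ref{p:gain}, \eqref{e:G} and Fatou's lemma. The functions in \eqref{e:87} converge almost everywhere, hence in $L^1(I)$. Summing \eqref{e:disc} over the cells between two points and using \eqref{e:relax2} gives (ii). Finally $\int v_1\cH(g^n(y))\to H(y)$ almost everywhere, so (iii) follows from \eqref{e:Hbdry}, \eqref{e:entropy} and Lemma~\ref{l:flux}(i).
\end{proof}

\subsection{Identification of the end states}

\begin{lemma}[End states]\label{l:ends}
The fluxes of $f$ are $(j,P,E)$. As $y\to\pm\infty$, the map $f(y+\cdot)$ converges locally in measure to $M_\pm$ in $\cL$, and $H(\pm\infty)=\int v_1\cH(M_\pm)$.
\end{lemma}

\begin{proof}
By Proposition~\ref{p:limit}(iii), $H$ has limits $H(\pm\infty)$ and $d\in L^1(\R)$. Define $G$ from $f$ as in \eqref{e:G}. Its integrals over unit intervals are bounded.

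Consider points $y_l\to-\infty$, outside the exceptional null sets, such that $G(y_l)$ is bounded and $d(y_l)\to0$. Such points exist by Chebyshev's inequality. A multiple of a Dirac mass on the axis has $j'E'=(P')^2$, so Lemma~\ref{l:compact} applies to $f(y_l)$. Every limit point has zero dissipation. It is therefore a Maxwellian with fluxes $(j',P',E')$ and entropy flux $H(-\infty)\in[-2\eta,0]$.

Since $2\eta<s_0$, Lemma~\ref{l:maxw}(iii) shows that this Maxwellian is not $M'_+$. So it is $M'_-$. Its entropy flux is non-positive, which forces $M'_-=M$. In particular $(j',P',E')=(j,P,E)$.

For $y_l\to+\infty$, the same argument shows that every limit point is $M_-$ or $M_+$. Its entropy flux is $H(+\infty)\le-\eta$, so it is $M_+$.

Thus, for any $\delta,K>0$, there is $\delta'>0$ such that $\operatorname{dist}_\cL(f(y),M_\pm)\le\delta$ for almost every $y$ with $\pm y\ge1/\delta'$, $G(y)\le K$ and $d(y)\le\delta'$. In a unit interval going to infinity, the last two conditions fail on a set of measure at most $C/K+o(1)$. This proves the convergence in measure.
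\end{proof}

\subsection{Proof of Theorem~\ref{t:shock}}

\begin{proof}[Proof of Theorem~\ref{t:shock}]
We return to the physical variable $x(y)=\int_0^y\rho^{-1}\dd y'$. This function is Lipschitz, and its derivative is positive almost everywhere. By Jensen's inequality and Proposition~\ref{p:limit}(i),
\[
x(y+1)-x(y)\ge\Big(\int_y^{y+1}\rho^{2/3}\dd y'\Big)^{-3/2}\ge c>0 .
\]
Hence $y\mapsto x$ is a bijection of $\R$ with locally absolutely continuous inverse, and $\dd y=\rho\dd x$. Moreover, unit intervals in $x$ correspond to intervals of bounded length in $y$.

We now regard $f$ as a function of $x$. H\"older's inequality gives $m_k^{5/3}\le\rho\,m_{5k/2}^{2/3}$, so the integrals of $m_k^{5/3}$ over unit intervals in $x$ are bounded. By Proposition~\ref{p:limit}(ii), $f$ is a weak solution of \eqref{e:main}. By Proposition~\ref{p:limit}(iii) and Lemma~\ref{l:ends},
\[
\int_\R D(f)\dd x=\int_\R d\dd y\le H(-\infty)-H(+\infty)=\int v_1\big(M_-\log M_--M_+\log M_+\big).
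\]
Since $\dd x\le c_0^{-1}\dd y$, the convergence in measure of Lemma~\ref{l:ends} also holds in the variable $x$. The $L^{5/3}$ bound on $m_k$ upgrades it to the convergence stated in the theorem.
\end{proof}

\end{document}
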